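\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Hn}{{\mathbb H}^n}
\newcommand{\HHH}{{\mathbb H}^3}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Rr}{{\mathbb R}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Tu}{{\mathcal T}}
\newcommand{\Ch}{{\mathcal C}}
\newcommand{\Ro}{{\mathcal R}}
\newcommand{\hh}{{\mathbf h}}

\begin{document}

\title{Surface Groups with Full Limit Set in Hyperbolic $n$-Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperbolic 3-manifold with the homotopy type of a closed surface may coincide with its convex core, and its injectivity radius is then bounded above in terms of the genus. We construct, in every dimension $n\geq 4$, a hyperbolic $n$-manifold with the homotopy type of a closed surface which coincides with its convex core. Thus a discrete surface group can have the whole sphere $S^{n-1}$ as its limit set. We prove the same for free groups of finite rank. The quotient manifolds contain embedded balls of arbitrarily large radius.
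\end{abstract}

\maketitle

\section{Introduction}

McMullen \cite{Bi} conjectured that there is little room in the convex core of a hyperbolic 3-manifold: the radius of a ball embedded in the core should be bounded in terms of the number of generators of the fundamental group. For manifolds homotopy equivalent to a closed surface, Kerckhoff and Thurston \cite{KT} bounded the injectivity radius in the core when there are no cusps, and Fan \cite{F} removed this restriction. Bowditch \cite{Bo} bounded the radius of embedded balls for each topological type, and Biringer and Souto \cite{BS} did so in terms of the rank and a lower bound on injectivity radius.

The theorems for surface groups hold because the convex core is swept out by surfaces of bounded area. In dimension three such surfaces can fill the entire manifold. This happens for doubly degenerate groups, such as the fiber group of a closed hyperbolic 3-manifold which fibers over the circle. In higher dimensions a one-parameter family of surfaces has positive codimension, and one might expect the convex core $C(N)$ to be thin. We will show that it can be the entire manifold in every dimension.

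\begin{theorem}\label{main}
Let $n\geq 4$. There is a complete orientable hyperbolic $n$-manifold $N$, homotopy equivalent to a closed surface, such that $C(N)=N$. Equivalently, $\Isom^+(\Hn)$ contains a discrete closed surface group whose limit set is $S^{n-1}$. It also contains a discrete free group of finite rank whose limit set is $S^{n-1}$. In both cases the quotient contains embedded balls of arbitrarily large radius.
\end{theorem}

These groups contain parabolic elements, as Fan's theorem allows. Cusps are not responsible for the phenomenon:

\begin{theorem}\label{nocusps}
Let $n\geq 4$. There is a discrete subgroup of $\Isom^+(\Hn)$ without parabolic elements, isomorphic to the free product of a closed surface group and a free group of finite rank, whose limit set is $S^{n-1}$. Its quotient contains embedded balls of arbitrarily large radius.
\end{theorem}

Infinitely generated free groups with full limit set are easy to build from ball packings. Finitely generated groups with full limit set in dimension $n\geq4$ arise as lattices and as normal subgroups of lattices, as in \cite{JNW,IMM}. The fiber of a hyperbolic surface bundle over a surface would be a surface group with limit set $S^3$, but we know of no such bundle. Free groups and surface groups are known to behave badly in other ways in higher dimensions; see the surveys \cite{K2,Mj}. Kapovich \cite{K1} found a finitely generated free group in dimension four with infinitely many cusps. Dular \cite{Du} recently found surface groups and free groups with no Cannon--Thurston map inside a convex cocompact group; compare Baker and Riley \cite{BR}. To our knowledge, no finitely generated free group or surface group with full limit set was known in any dimension above three. We do not know whether such a group can be purely loxodromic, or whether its quotient can have bounded injectivity radius.

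Our construction starts from the fiber group $A$ of a fibered hyperbolic 3-manifold. We add free generators which glue copies of $\HHH$ along geodesics, called lanes, that run out the ends of $\HHH/A$. Where two lanes come close, the limit sets of successive copies link up into a necklace. The lanes are chosen by symbolic dynamics, so that finitely many generators carry an arbitrarily long list of instructions, and the necklace can be steered along a prescribed arc. One more generator places a copy of the necklace in the domain of discontinuity of its own group. We steer this copy into each remaining open set in turn, by smaller and smaller deformations, and pass to the limit.

Several ingredients are borrowed. They include bending \cite{JM}, shadowing for geodesic flows, the use of separability to make room for a combination theorem \cite{Lo,BC}, and Klein--Maskit combination \cite{Ma}. The idea of making a direction transverse to a fiber parabolic appears in \cite{K1}, and chains of round balls along curves are used in \cite{GLT}.

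Section 2 collects background material. In Section 3 we construct the lanes, and in Section 4 we study the resulting groups and their deformations. The main theorems are proved in the last section.

\section{Hyperbolic Geometry and Kleinian Groups}

Throughout, $n\geq4$ and $\Hn$ is the upper half-space, with boundary $\Sp=\Rr^{n-1}\cup\{\infty\}$. A discrete group has a limit set $\Lambda$ and a domain of discontinuity $\Omega=\Sp-\Lambda$. Its convex core is the whole quotient exactly when $\Lambda=\Sp$. Passing to a subgroup of finite index does not change $\Lambda$.

A set $Y\subset\Sp$ is \emph{wandering} for a representation $\rho$ if $\rho(\gamma)Y\cap Y=\emptyset$ for all $\gamma\neq1$. If a nonempty open set is wandering, then $\rho$ is discrete and faithful and the set lies in $\Omega$. We also use the convergence property: an unbounded sequence of isometries has a subsequence $g_i$ and points $\xi^\pm\in\Sp$ such that $g_i^{\pm1}\to\xi^\pm$ uniformly on compact subsets of $\Sp-\{\xi^\mp\}$.

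\begin{theorem}[{\cite[Lem 1.1]{GM}}]\label{closed}
If a finitely generated group has no nontrivial nilpotent normal subgroup, then any limit of its discrete faithful representations in $\Isom(\Hn)$ is discrete and faithful.
\end{theorem}

\begin{theorem}\label{threeman}
There exist both closed and cusped orientable hyperbolic 3-manifolds $M_0$ of finite volume which fiber over the circle and contain a closed, orientable, embedded, nonseparating totally geodesic surface. Every finitely generated subgroup of $\pi_1(M_0)$ is an intersection of subgroups of finite index.
\end{theorem}

Arithmetic manifolds of both kinds contain closed immersed totally geodesic surfaces \cite[Chap 9]{MR}. These become embedded and nonseparating in a finite cover \cite{Lo,Lu}. Separability and virtual fibering are due to Agol \cite{A} and Wise \cite{W}. In any further finite cover, each component of the preimage of the surface is still nonseparating. Indeed, a loop which crosses the surface once has a closed elevation crossing that component, always in the same direction.

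We write $(z|z')_x$ for the Gromov product, and $\delta$ for the hyperbolicity constant of $\Hn$. The \emph{defect} of a path is its length minus the distance between its endpoints. Passing to a subpath, or replacing a subpath by a geodesic, does not increase the defect.

\begin{lemma}\label{broken}
For every $C$ there is $C'$ with the following property. Let $[p_1,q_1],\dots,[p_m,q_m]$ be segments in $\Hn$ of length at least $C'$, such that each broken geodesic $p_jq_jp_{j+1}q_{j+1}$ has defect at most $C$. Then $[p_1,q_m]$ passes within $C'$ of every point of every $[p_j,q_j]$, and
$$d(p_1,q_m)\geq\tfrac12\sum d(p_j,q_j)+\sum d(q_j,p_{j+1}).$$
\end{lemma}

\begin{proof}
Let $z_j$ be the midpoint of $[p_j,q_j]$, and put $z_0=p_1$, $z_{m+1}=q_m$. Both $(z_{j+1}|q_j)_{z_j}$ and $(z_{j-1}|p_j)_{z_j}$ are at least $(C'-C)/2$, while $(p_j|q_j)_{z_j}=0$. For large $C'$ it follows that $(z_{j-1}|z_{j+1})_{z_j}\leq2\delta$. Consecutive $z_j$ are far apart, so the usual induction gives $(z_i|z_k)_{z_j}\leq4\delta$ for $i<j<k$. Hence the whole path has defect at most $m(C+8\delta)$, which gives the inequality. Moreover $[p_1,q_m]$ passes near each $z_j$, and $[z_j,z_{j+1}]$ passes near $q_j$ and $p_{j+1}$, with bounds depending only on $C$. Convexity of distance finishes the proof.
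\end{proof}

\begin{lemma}\label{separator}
A compact set $X\subset\Sp$ which separates $p$ from $q$ contains a minimal compact set $X'$ separating them. If $X=X_1\cup X_2$, where the $X_j$ are compact and meet in at most two points, then $X'$ lies in $X_1$ or in $X_2$.
\end{lemma}

\begin{proof}
A nested intersection of compact separating sets separates, so $X'$ exists. Put $U_j=\Sp-(X'\cap X_j)$. Since $\dim\Sp\geq3$, we have $H_1(U_1\cup U_2)=0$. By the Mayer--Vietoris sequence, one of the sets $X'\cap X_j$ separates $p$ from $q$. By minimality it equals $X'$.
\end{proof}

\begin{lemma}\label{balls}
Let $\Gamma$ be discrete and torsion-free. Suppose that $Z\subset\Sp$ has positive measure and that $gZ\cap Z$ is null for all $g\neq1$ in $\Gamma$. Then $\Hn/\Gamma$ contains embedded balls of arbitrarily large radius.
\end{lemma}

\begin{proof}
Let $\mu_x$ be visual measure from $x$. As $x$ tends along a ray to a density point of $Z$, we have $\mu_x(\Sp-Z)\to0$. If $g\neq1$ and $d(x,gx)\leq D$, then
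$\mu_x(Z)\leq\mu_x(\Sp-gZ)\leq e^{(n-1)D}\mu_x(\Sp-Z)$.
This fails far enough along the ray.
\end{proof}

\section{Tracks and Lanes}

A track is a chain of balls in $\Sp$ which records where a necklace should go. In this section we define tracks and show how to encode one in finitely many geodesics of $\HHH$.

\subsection{The Model Necklace}

Let $c=(0,\frac12,0,\dots,0)$. Write $B(r)\subset\Rr^{n-1}$ for the closed ball of radius $r$ about $c$, and put $B=B(1.1)$. A hat denotes the closed half-ball in $\Hn\cup\Sp$ over a ball. Let ${\mathbb H}^4$ be the subspace over $\Rr^3$, and let $\HHH\subset{\mathbb H}^4$ be the unit hemisphere centered at $c$. Set
$$F=\HHH\cap\{x_3=0\},\qquad W_0=\HHH\cap\{x_3\geq0\},$$
and let $o\in F$ be the point above $c$. The \emph{wedge} $W$ is the union of the two half-spaces obtained by rotating $W_0$ about $F$ in ${\mathbb H}^4$ through small angles $\pm\theta$.

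Let $H\cong PSL_2(\Rr)$ be the group of orientation-preserving isometries of $F$, extended trivially in the normal directions. It preserves $W_0$ and $W$. We call its elements \emph{frames}. Fix a unit speed geodesic $\ell_0$ in $F$, let $a_t\in H$ translate along it, and let $n_r\in H$ be the horocyclic subgroup with $a_{-t}n_ra_t=n_{e^tr}$. Let $\mathsf M<\Isom(\Hn)$ be the pointwise stabilizer of $\ell_0$; it commutes with $a_t$. We give $\Isom(\Hn)$ a left-invariant Riemannian metric in which $n_r$ is within $|r|$ of the identity.

Consider the Euclidean isometry
$$T(x)=(x_1+\tfrac65,\,-x_2,\,-x_3,\,x_4,\dots,x_{n-1}).$$
The planes $T^kF$ are bounded by unit circles in $\Rr^2$, and consecutive circles cross. So $F\cap TF$ is a geodesic. It is also the intersection of $W_0$ and $TW_0$, which lie on opposite sides of $\{x_3=0\}$. For $|k|\geq2$, the half-balls $\hat B$ and $T^k\hat B$ are disjoint. Write
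$$T=u_+J_0u_-^{-1},\qquad u_\pm\in H,\quad u_\pm\ell_0=F\cap T^{\pm1}F,\quad J_0\in\mathsf M .$$
An \emph{$\eta$-step} is a triple $(u,J,u')\in H\times\mathsf M\times H$ whose entries are within $\eta$ of $u_+,J_0,u_-$. Its \emph{value} is $uJu'^{-1}$.

\begin{lemma}\label{threesteps}
For every $\eta_0>0$, each element of some neighborhood $\mathcal U$ of $T^3$ is the product of the values of three $\eta_0$-steps.
\end{lemma}

\begin{proof}
In the hyperboloid model, $T^kF$ corresponds to a 3-dimensional subspace $V_k$. These are hyperplanes in the 4-dimensional subspace which corresponds to $\Rr^2$. The centers of four consecutive circles form a parallelogram which is not a rectangle, so they are not concyclic. Hence the normals of four consecutive $V_k$ are independent. So $V_{k-1}\cap V_k\cap V_{k+1}$ is spanned by a vector $v_k$ lying in neither $V_{k-2}$ nor $V_{k+2}$. It follows that $v_{k-1},v_k,v_{k+1}$ is a basis of $V_k$.

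Given $g$ near $T^3$, put $v_k'=v_k$ for $k=-1,0,1$ and $v'_k=gT^{-3}v_k$ for $k=2,3,4$. Let $V'_k$ be the span of $v'_{k-1},v'_k,v'_{k+1}$. Choose $g_k$ near $T^k$ with $g_kV_0=V'_k$ for $0\leq k\leq3$, taking $g_0=1$ and $g_3=g$. Each $f=g_k^{-1}g_{k+1}$ is near $T$, and $F\cap fF$ is a geodesic near $u_+\ell_0$. Choose $u,u'$ near $u_+,u_-$ with $u\ell_0=F\cap fF=fu'\ell_0$. Then $u^{-1}fu'=Ja_t$ with $J$ near $J_0$ and $t$ small, and we absorb $a_t$ into $u'$.
\end{proof}

Choose in turn $\theta$, $\eta_1$, and $\eta_0\ll\eta_1$ so small that the following hold for suitable constants $\alpha\in(0,2\theta]$, $C_0$, $C_1$ and for every $2\eta_0$-step $(u,J,u')$.
\begin{itemize}
\item[(M1)] If $g$ is within $\eta_1$ of the identity, then $gW\subset\hat B(1.05)$ and $d(go,o)\leq1$.
\item[(M2)] Normal vectors to $\ell_0$ which point into $W$ and into $JW$ make an angle of at least $\alpha$.
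\item[(M3)] We have $u\ell_0\subset T\hat B$ and $u'\ell_0\subset T^{-1}\hat B$. The points $u\ell_0(0)$ and $u'\ell_0(0)$ are within $C_0$ of $o$, and every segment from $u\ell_0$ to $u'\ell_0$ passes within $C_0$ of $o$.
\item[(M4)] If $z\in\hat B(1.05)$, $z'\notin\hat B(1.07)$ and $d(o',o)\leq1$, then $(z|z')_{o'}\leq C_1$.
\end{itemize}
For (M2), use $W_0\cap J_0W_0=\ell_0$. For (M3) and (M4), use the fact that Gromov products between disjoint compact subsets of $\Hn\cup\Sp$ are bounded.

Next fix a large constant $R$. The requirement on it is stated after Lemma \ref{straight} and involves only $\alpha,C_0,C_1$. Finally fix $\eta,\epsilon>0$ which are small compared with $\eta_0$ and with the size of $\mathcal U$.

\subsection{Tracks}

Let $\kappa:[0,t_*]\to\Rr^{n-1}$ be a smooth embedded unit speed arc, and let $O(t)\in SO(n-1)$ be a smooth path with first column $\kappa'(t)$. Let $r$ be an $\eta'$-Lipschitz function which is positive on $[0,t_*)$. Assume that near $t_*$ the path $O$ is constant and $r(t)=\eta'(t_*-t)$. With $\omega$ the linear part of $T$, put
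$$t_0=0,\qquad t_{k+1}=t_k+\tfrac65r(t_k),\qquad h_k(x)=\kappa(t_k)+r(t_k)O(t_k)\omega^kx .$$
We call $\hh=(h_k)$ a \emph{track} if $h_0=1$ and
\begin{itemize}
\item[(T1)] $h_k^{-1}h_{k+1}$ is within $\eta$ of $T$ for all $k$;
\item[(T2)] the balls $B_k=h_kB$ satisfy $B_j\cap B_k=\emptyset$ for $|j-k|\geq2$.
\end{itemize}
We fix $\eta'$ so small that both conditions hold, with room to spare, whenever $O$ is constant. In particular, tracks exist.

The radii of the $B_k$ eventually decay geometrically, and the balls converge to the \emph{tip} $\zeta=\kappa(t_*)$. The \emph{tube} $\Tu$ is the union of their interiors, the \emph{exterior} is $E=\Sp-\Tu$, and the \emph{wall} is $\partial\Tu-\{\zeta\}$. The wall is a chain of spheres, each with at most two disjoint caps removed. Since $n\geq4$, it is a connected hypersurface.

A \emph{continuation} of $\hh$ is a smooth embedded arc $\sigma\subset\Rr^{n-1}$ which begins as the straight prolongation of $\kappa$ at $\zeta$, ends with a straight segment, and meets $\overline\Tu$ only at $\zeta$.

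\begin{lemma}\label{follow}
For each continuation $\sigma$ there are tracks $\hh^i$, whose tip is the far end of $\sigma$, such that $\hh^i$ agrees with $\hh$ up to an index $k_i\to\infty$ and its later balls lie in arbitrarily small neighborhoods of $\sigma$ as $i\to\infty$.
\end{lemma}

We say that these tracks \emph{follow} $\sigma$.

\begin{proof}
Extend $\kappa$ and $O$ along $\sigma$ to an interval $[0,t_{**}]$. For small $r_0$, replace $r$ by $\max(r,r_0)$ on $[0,t_*]$ and by $\min(r_0,\eta'(t_{**}-t))$ beyond $t_*$. Only the balls of size $O(r_0)$ change. The arc is straight near $\zeta$, and it is nearly straight at scale $r_0$ everywhere. This gives (T1), and (T2) for nearby parameters. For distant parameters, (T2) holds because the arc is embedded and $\sigma$ misses the old balls. Let $r_0\to0$.
\end{proof}

\subsection{A Bent Fiber Group}

Take $M_0=\HHH/G_0$ as in Theorem \ref{threeman}, placed so that $F$ covers the totally geodesic surface. The stabilizer $\Delta$ of $F$ in $G_0$ is a cocompact subgroup of $H$. Let $\phi:G_0\to\mathbb Z$ be induced by the fibration. The fiber group is free or is a closed surface group with limit set $\partial\HHH$, so it does not contain $\Delta$. After passing to a finite cyclic cover we may assume that $\phi(\Delta)=\mathbb Z$.

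Let $J_1,\dots,J_m$ be $\epsilon$-dense in the $\eta_0$-ball about $J_0$ in $\mathsf M$. There will be $2m$ \emph{types} of lanes, $\lambda\in\{1^\pm,\dots,m^\pm\}$. Choose frames $p_\lambda$ such that, for any $p'_\lambda$ within $5\epsilon$ of $p_\lambda$, the geodesics $p'_\lambda\ell_0$ are at least $R$ from one another, from $o$, and from $T^{\pm1}\hat B$. To do this, translate one frame into very small half-planes of $F$, near distinct points of $\partial F$ outside $T^{\pm1}B$. Let $\mathcal K\subset H$ be the closed 1-neighborhood of $u_\pm$ and the $p_\lambda$.

\begin{lemma}\label{roads}
For every sufficiently large $L$ there is a finite set $\mathcal E\subset\Delta\cap\phi^{-1}(1)$ with the following properties.
\begin{enumerate}
\item For all $y,y'\in\mathcal K$ there are $e\in\mathcal E$ and $|r|\leq\epsilon$ such that $e^{-1}yn_ra_L$ is within $\epsilon$ of $y'$.
\item $\mathcal E$ freely generates a Schottky group $\Theta$. Represent a vertex $g$ of its Cayley tree by $go$, and a line by the geodesic with the same ends. Then disjoint vertices or lines are represented by sets at least $R$ apart.
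\end{enumerate}
\end{lemma}

\begin{proof}
Choose a fine finite net of pairs $(y_j,y'_j)$ for $\mathcal K\times\mathcal K$, such that the forward endpoints of the $y_j\ell_0$ and the backward endpoints of the $y'_j\ell_0$ are all distinct. The group $\Delta\cap\ker\phi$ has limit set $\partial F$, so its geodesic flow is topologically mixing \cite{Da}. Hence for all large $L$ there are $e_j\in\Delta\cap\phi^{-1}(1)$ with
$$y_jv_j\,a_L=e_j\,y'_jv'_j,$$
where $v_j,v'_j\to1$ as $L\to\infty$. If $y$ is near $y_j$, we can write $yn_r=y_jv_jw$ with $r$ small and $w$ a small element of the weak stable subgroup. Then $e_j^{-1}yn_ra_L=y'_jv'_j(a_{-L}wa_L)$, and the last factor is small. This proves (1).

As $L\to\infty$, the points $e_j^{\pm1}o$ tend to the distinct endpoints above. Fix half-planes $D(e_j^{\pm1})$ about those endpoints which have disjoint closures and miss $o$. For large $L$, each $e\in\mathcal E^{\pm1}$ maps $F-D(e^{-1})$ into $D(e)$, at distance at least $R$ from $F-D(e)$. So $\Theta$ is a Schottky group. Disjoint vertices or lines are separated by an edge, which we may translate to be $(1,e)$. Their representatives then lie in the two convex sets just mentioned.
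\end{proof}

Fix such an $L>R+4C_0$, large enough for the estimate in Proposition \ref{lanes} below, and fix $\tau\in\mathcal E$. Let $C_\Theta$ be the closed convex hull of $\Theta o$. The groups $\Theta$ and $\Delta$ act cocompactly on $C_\Theta$ and $F$. So only finitely many double cosets of $\Theta$ move $C_\Theta$ to within $R$ of itself, and likewise for $\Delta$ and $F$. By separability there is a subgroup $G\supset\Theta$ of finite index in $G_0$ such that
\begin{equation}\label{sep}
d(gC_\Theta,C_\Theta)\geq R\ \ (g\in G-\Theta),\qquad d(gF,F)\geq R\ \ (g\in G-\Delta).
\end{equation}
Let $A=G\cap\ker\phi$ be its fiber group. It is a closed surface group if $M_0$ is closed, and is free of finite rank otherwise. Its limit set is $\partial\HHH$, and $G=A\Theta$.

The $G$-translates of $F$ will be called \emph{planes}, and the closures of their complementary components \emph{regions}. Let $\chi:G\to\{\pm1\}$ be the mod 2 intersection number with the nonseparating surface $F/(G\cap\Delta)$. It is trivial on $G\cap\Delta$, and hence nontrivial on $A$.

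Bend $\HHH$ in ${\mathbb H}^4$ along each plane $gF$ through the angle $\chi(g)(\pi-2\theta)$, as in \cite{JM}. This gives a map $\beta:\HHH\to{\mathbb H}^4$ which is isometric on each region. We normalize it to be the identity on $F$ and to send the two regions adjacent to $F$ into the two halves of $W$. Precomposing with $g\in G$ multiplies all the bending angles by $\chi(g)$. So there is a representation $\rho_0:G\to\Isom({\mathbb H}^4)\subset\Isom(\Hn)$ with $\beta g=\rho_0(g)\beta$. It is the inclusion on $G\cap\Delta$, and $\rho_0(g)$ reverses orientation exactly when $\chi(g)=-1$.

\subsection{Encoding a Track}

\begin{proposition}\label{lanes}
To each track we can assign indices $i(k)\in\{1,\dots,m\}$ for $k\geq0$, frames $f_\lambda$, and elements $\gamma_{\lambda,k}\in\Theta$ for $k\in\mathbb Z$, with $\phi(\gamma_{\lambda,k})=k$ and $\gamma_{\lambda,k}^{-1}\gamma_{\lambda,k+1}\in\mathcal E$, so that the frames $y_{\lambda,k}=\gamma_{\lambda,k}^{-1}f_\lambda a_{kL}$ have the following properties.
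\begin{enumerate}
\item For $k\geq0$, the triple $(y_{i(k)^+,k},\,J_{i(k)},\,y_{i(k)^-,k+1})$ is a $2\eta_0$-step. Every other $y_{\lambda,k}$ is within $5\epsilon$ of $p_\lambda$.
\item Let $g_k$ be the product of the values of the first $k$ of these steps. Then $g_k$ is within $\eta_1$ of $h_k$.
\item If two tracks agree up to index $k$, then their $i(j)$ and $\gamma_{\lambda,j}$ agree for $j\leq k-3$, and their frames $f_\lambda$ differ by $O(e^{-kL})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will assign a target in $\mathcal K$ to each $y_{\lambda,k}$ and reach the targets one level at a time. Suppose that a provisional $f_\lambda$ has been found with $y_{\lambda,k}$ within $\epsilon$ of its target. Apply Lemma \ref{roads}(1) to $y_{\lambda,k}$ and the next target. Put $\gamma_{\lambda,k+1}=\gamma_{\lambda,k}e$, and replace $f_\lambda$ by $f_\lambda n_{re^{-kL}}$. Now $y_{\lambda,k+1}$ is within $\epsilon$ of its target, and
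\begin{equation}\label{retro}
y_{\lambda,j}\ \text{ has moved by at most }\ \epsilon e^{-(k-j)L}\qquad(j\leq k).
\end{equation}
So the process converges. For $k<0$ all targets are the $p_\lambda$. To obtain this half, start at level $-N$, translate so that $\gamma_{\lambda,-1}=\tau^{-1}$, and take a subsequential limit as $N\to\infty$. We fix the result once and for all. By \eqref{retro}, every frame stays within $5\epsilon$ of its target.

We choose the steps in blocks of three. When level $3j-1$ has been reached, let $\tilde g_{3j}$ be the product defining $g_{3j}$, computed from the current frames, with the target in place of the frame of level $3j$. Thus $\tilde g_0=1$. Suppose that $\tilde g_{3j}^{-1}h_{3j+3}\in\mathcal U$. By Lemma \ref{threesteps}, it is the product of the values of three $\eta_0$-steps $(u,J,u')$. For each of these, at $k=3j,3j+1,3j+2$, choose $J_{i(k)}$ within $\epsilon$ of $J$, and make $u$ and $u'$ the targets of $y_{i(k)^+,k}$ and $y_{i(k)^-,k+1}$. All other targets are the $p_\lambda$.

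Right multiplication by the value of a $2\eta_0$-step is $K$-Lipschitz, for a constant $K$ depending only on the model. Take $e^L\geq2K$. By \eqref{retro}, every later value of $g_{3j}$ differs from $\tilde g_{3j}$ by at most a constant times $\epsilon\sum_{l\geq0}(Ke^{-L})^l$. Therefore $\tilde g_{3j+3}$ and the final $g_{3j+3}$ are within $K'\epsilon$ of $h_{3j+3}$, where $K'$ is independent of $j$, $L$ and $\epsilon$. Since $\eta$ and $\epsilon$ are small, (T1) gives $\tilde g_{3j+3}^{-1}h_{3j+6}\in\mathcal U$, and the induction continues. The two intermediate $g_k$ are within $O(\eta_0)$ of $h_k$, which proves (2). If every choice is made by a fixed rule from the data available at the time, then (3) follows from \eqref{retro}.
\end{proof}

\section{Necklace Groups and Their Deformations}

Let $\Gamma=A*\langle t_1,\dots,t_m\rangle$. Each track determines a representation $\rho$ of $\Gamma$ by
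$$\rho|_A=\rho_0,\qquad\rho(t_i)=f_{i^+}\,a_{-L}\,J_i\,f_{i^-}^{-1}.$$
In this section we show that $\rho$ is discrete, describe its domain of discontinuity, and see what happens when the track is extended.

\subsection{A Tree of Hyperbolic Spaces}

A \emph{hub} is a point $go\in\HHH$ with $g\in G$, and its \emph{level} is $\phi(g)$. A \emph{lane} of type $\lambda$ is a geodesic $bf_\lambda\ell_0$ with $b\in A$. We say that it \emph{visits} the hubs $b\gamma_{\lambda,k}o$. The group $A$ acts simply transitively on the hubs of each level. So a hub $go$ of level $k$ is visited by exactly one lane of each type, namely $gy_{\lambda,k}\ell_0$ with time shifted by $kL$. At this hub we call the lane of type $i(k)^+$ \emph{special} if $k\geq0$, and the lane of type $i(k-1)^-$ \emph{special} if $k\geq1$.

\begin{lemma}\label{apart}
Distinct planes, and distinct hubs, are at least $R$ apart. A lane is at least $R$ from each hub at which it is not special. Two lanes are at least $R$ apart unless they are the two special lanes at a hub.
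\end{lemma}

\begin{proof}
By \eqref{sep} we need only consider hubs and lanes in one translate of $C_\Theta$. By Lemma \ref{roads}(2) we need only consider those at a common hub. For these, use Proposition \ref{lanes}(1) and the choice of the $p_\lambda$.
\end{proof}

Form a space $\X$ from $\Gamma\times\HHH$ by the identifications
$$(\gamma b,z)\sim(\gamma,bz)\ \ (b\in A),\qquad(\gamma t_i,f_{i^-}\ell_0(t+L))\sim(\gamma,f_{i^+}\ell_0(t)).$$
It consists of \emph{copies} of $\HHH$, glued in pairs along lanes in the pattern of the Bass--Serre tree of $\Gamma$. Distinct lanes are uniformly separated and have no common ends. Thus $\X$ is a proper CAT($-1$) space \cite[Chap II.11]{BH}. The formula $\Phi(\gamma,z)=\rho(\gamma)\beta(z)$ defines an equivariant 1-Lipschitz map $\Phi:\X\to\Hn$.

Let $P_0$ be the copy $\{1\}\times\HHH$, with hub $o_0=(1,o)$. Given a hub $o_k$ of level $k$ in a copy $P_k$, cross its special lane of type $i(k)^+$ into the next copy $P_{k+1}$. Let $o_{k+1}$ be the hub of level $k+1$ which this lane visits in $P_{k+1}$. We call the sequence $\Ch=(P_k,o_k)_{k\geq0}$, and each of its translates, a \emph{chain}. By (M3), $d(o_k,o_{k+1})\leq2C_0$. Each hub of level $k\geq0$ is $\gamma o_k$ for exactly one $\gamma$.

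Explicitly, write $\gamma_{\lambda,k}=b_{\lambda,k}\tau^k$ with $b_{\lambda,k}\in A\cap\Theta$. Then $o_k=(\hat g_k,\tau^ko)$, where $\hat g_0=1$ and $\hat g_{k+1}=\hat g_k\,b_{i^+,k}^{-1}\,t_i\,b_{i^-,k+1}$ for $i=i(k)$. Since $b_{\lambda,k}^{-1}f_\lambda=\tau^ky_{\lambda,k}a_{-kL}$, induction gives $\rho(\hat g_k)\tau^k=g_k$. By (M1),
\begin{equation}\label{pearl}
\Phi\text{ maps the two regions containing $o_k$ into }g_kW\subset h_k\hat B(1.05).
\end{equation}
These wedges form the necklace.

Cut a geodesic of $\X$ at the points where it changes copies or crosses a plane transversally. Each resulting \emph{segment} lies in a region, so $\Phi$ is isometric on it. A segment is \emph{long} if its length is at least $R/2$, and \emph{short} otherwise.

\begin{lemma}\label{straight}
Suppose that the first and last segments of a geodesic in $\X$ are long. Then the images of its long segments satisfy the defect hypothesis of Lemma \ref{broken}, with $C$ depending only on $\alpha,C_0,C_1$. If the geodesic ends at a hub $\gamma o_k$, this remains true when we append any initial segment of a ray from $\Phi(\gamma o_k)$ to a point of $\rho(\gamma)E$.
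\end{lemma}

\begin{proof}
First consider two adjacent long segments. At their common endpoint the geodesic crosses a plane or a lane, and its component tangent to that plane or lane does not change. In $\Hn$, the normal components of the two segments make an angle of at least $\alpha$, by (M2) and $\alpha\leq2\theta$. So the image segments meet at an angle of at least $\min(\alpha,\pi/2)$, which bounds the defect.

Now consider a short segment. Its endpoints lie on the same plane, so it lies in that plane, and both endpoints are lane crossings. By Lemma \ref{apart} it joins the two special lanes at a hub, and by (M3) it passes within $C_0$ of that hub. If two short segments are adjacent, they pass near hubs visited by their common lane. Because $L>R+4C_0$, these are consecutive hubs of one chain.

So a maximal sequence of short segments, which we call a \emph{run}, follows a chain. After translating, it lies in the copies strictly between $P_i$ and $P_j$, where $|i-j|\geq2$. It is preceded by a long segment $[w,z]\subset P_i$ and followed by a long segment $[z',w']\subset P_j$. The geodesic passes within $3C_0$ of $o_i$ after $z$, so the path $wzo_i$ has defect at most $6C_0$. This path lies in a single region, so the same is true of its image. The same holds for $o_jz'w'$.

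By \eqref{pearl}, the points $\Phi(w),\Phi(o_i)$ lie in $h_i\hat B(1.05)$, and $\Phi(o_j),\Phi(w')$ lie in $h_j\hat B(1.05)$. Two applications of (T2) and (M4) show that the broken geodesic through these four points has defect at most $4C_1$. Hence the broken geodesic $\Phi(w)\Phi(z)\Phi(z')\Phi(w')$ has defect at most $4C_1+12C_0$.

For the last statement, take $\gamma=1$. The image of the last segment lies in $h_k\hat B(1.05)$, while $E$ misses the interior of $B_k$. Apply (M4) at $\Phi(o_k)$.
\end{proof}

Let $C'$ be the corresponding constant from Lemma \ref{broken}. Our requirement on $R$ is that $R/2>C'+C_1+1$. From now on $\Lambda$ and $\Omega$ refer to $\rho(\Gamma)$.

\begin{proposition}\label{necklace}
For every track the following hold.
\begin{enumerate}
\item Let $\gamma\neq1$, and let $P_k$ be a copy of $\Ch$ nearest to $\gamma\Ch$ in the Bass--Serre tree. Then $\rho(\gamma)E\subset h_kB(1.07)$. In particular $E$ is wandering, so $\rho$ is discrete and faithful.
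\item $\Phi$ is a quasi-isometric embedding. It induces a homeomorphism $\partial\X\to\Lambda$, and $\Lambda\cap E=\{\zeta\}$.
\item If $M_0$ is closed, then every nontrivial element of $\rho(\Gamma)$ is loxodromic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider the geodesic from $o_k$ to the hub of $\gamma\Ch$ in the copy nearest to $P_k$. These are distinct hubs. The geodesic does not leave $P_k$ through a lane which is special at $o_k$, since such a lane leads to $P_{k\pm1}$. By Lemma \ref{apart} its first segment is long, and so is its last.

Let $z$ be the image of the far end of the first segment, and let $\xi\in\rho(\gamma)E$. By Lemmas \ref{straight} and \ref{broken}, the ray from $\Phi(o_k)$ to $\xi$ passes within $C'$ of $z$. Hence $(z|\xi)_{\Phi(o_k)}\geq R/2-C'>C_1$. Now apply \eqref{pearl} and (M4).

(2) The points at distance at least $R/2$ from all planes are $R/2$-dense in $\X$. A geodesic between two of them is a single segment, or has long first and last segments. A run between $P_i$ and $P_j$ has length less than $|i-j|R/2$. Its endpoints are within bounded distance of $o_i$ and $o_j$. The radii of the $B_k$ eventually decay geometrically, so $d(\Phi(o_i),\Phi(o_j))$ grows at least linearly in $|i-j|$, with constants depending on the track. There are fewer runs than long segments. So the inequality in Lemma \ref{broken} shows that $\Phi$ is a quasi-isometric embedding.

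The boundaries of the copies are dense in $\partial\X$, and they map onto the limit sets of the conjugates of $\rho(A)$. Hence $\Phi(\partial\X)=\Lambda$. In particular $\zeta=\lim\Phi(o_k)\in\Lambda$. By (1), $\Lambda\subset\{\zeta\}\cup\bigcup h_kB(1.07)$.

(3) A nontrivial element of $A$ has an axis in $P_0$. An element which is not conjugate into $A$ translates along the Bass--Serre tree, and lanes are uniformly separated. So every nontrivial element has positive stable translation length on $\X$, and (2) applies.
\end{proof}

\subsection{The Domain of Discontinuity}

\begin{lemma}\label{components}
The group $\rho(\Gamma)$ acts transitively on the components of $\Omega$. Some component is preserved by $A\cap\ker\chi$ and, for each $i$, by an element $t_i'\in At_iA$.
\end{lemma}

\begin{proof}
For each copy $P$, the set $\Lambda_P=\Phi(\partial P)$ is a topological 2-sphere. Two of these spheres share the ends of a lane if the copies are adjacent, and are disjoint otherwise.

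Suppose that a compact subset of $\Lambda$ separates two points, and let $X'$ be a minimal separating subset. Each lane divides $\Lambda\cong\partial\X$ into two closed halves which meet in two points. By Lemma \ref{separator}, $X'$ lies in one half. So a geodesic of $\X$ joining two points of $X'$ crosses no lane transversally, and any two points of $X'$ lie on a common sphere $\Lambda_P$. A separating set is uncountable, so some point of $X'$ lies on only one sphere. Hence $X'\subset\Lambda_P$ for a single $P$. By Alexander duality, $n=4$ and $X'=\Lambda_P$. In particular, $\Omega$ is connected when $n\geq5$.

Now let $n=4$. Say that a component $U$ \emph{borders} $P$ if $\Lambda_P\subset\partial U$. Since $\Lambda$ is nowhere dense, $\Omega$ is disconnected and each $\partial U$ separates. So every component borders some copy. If distinct components $U,U'$ border $P$, then some $\Lambda_{P'}$ separates them, and $\Lambda_P\subset\overline U\cap\overline{U'}\subset\Lambda_{P'}$ forces $P'=P$. So at most one component borders $P$ from each side.

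An element of $A$ preserves the orientation of $\Lambda_{P_0}$, so it exchanges the two sides exactly when it reverses the orientation of $\Sp$, that is, when $\chi=-1$. Such elements exist. Hence exactly one component borders each copy from each side, and the action on components is transitive.

Finally let $P,P'$ be adjacent. Let $U$ border $P$ on the side containing $\Lambda_{P'}$, and let $U'$ border $P'$ on the side containing $\Lambda_P$. Neither $\Lambda_P$ nor $\Lambda_{P'}$ separates $U$ from $U'$. No other sphere does so, because it misses the two points of $\Lambda_P\cap\Lambda_{P'}\subset\overline U\cap\overline{U'}$. Thus $U=U'$.

So if $U_0$ borders $P_0$, there are $b,b'\in A$ such that the component bordering both $P_0$ and $t_iP_0$ equals $\rho(b)U_0$ and also $\rho(t_ib')U_0$. Take $t'_i=b^{-1}t_ib'$.
\end{proof}

\subsection{Extending the Track}

Let tracks $\hh^i$ follow a continuation $\sigma$ of $\hh$, and mark their data by the index $i$. By Proposition \ref{lanes}(3), $\rho_i\to\rho$. The next lemma says that the new necklace creates nothing at a definite distance from $\Lambda$ and the orbit of $\sigma$. It also applies when $\hh^i=\hh$ and $\sigma=\{\zeta\}$. In that case it shows that the translates of $E$ are locally finite in $\Omega$.

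\begin{lemma}\label{stable}
Let $Y\subset\Omega$ be compact and disjoint from $\rho(\Gamma)\sigma$. There is a finite set $\mathcal S\subset\Gamma$ such that $\rho_i(\gamma)(Y\cup E_i)\cap Y=\emptyset$ for all $\gamma\notin\mathcal S$ and all large $i$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. Let $\gamma_i$ be distinct nontrivial elements, and let $\xi_i\in\rho_i(\gamma_i)E_i$ converge to $\xi$. We claim that
\begin{equation}\label{accum}
\xi\in\Lambda\cup\rho(\Gamma)\sigma .
\end{equation}

Fix $x_0\in P_0$ at distance $R/2$ from $F$. Let $c_i$ be the geodesic in $\X_i$ from $x_0$ to the hub of $\gamma_i\Ch_i$ in the copy nearest $P_0$. Its first and last segments are long. A ball of given radius about $x_0$ involves only finitely many copies, lanes and hubs, of bounded level. By Proposition \ref{lanes}(3), these have the same labels for all large $i$, and the gluing maps and the $\Phi_i$ converge on the ball. Since a hub lies on at most one chain, the length of $c_i$ tends to infinity. So $c_i$ converges to a ray $c_\infty$ in $\X$, and $\Phi_ic_i\to\Phi c_\infty$ locally uniformly. There are two cases.

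Suppose that for each $t$ there is $t'$ such that $c_i[t,t']$ meets a long segment for all large $i$. By Lemmas \ref{straight} and \ref{broken}, the ray from $\Phi_i(x_0)$ to $\xi_i$ passes within $C'$ of $\Phi_ic_i[t,t']$. In the limit, the ray from $\Phi(x_0)$ to $\xi$ passes within $C'$ of points arbitrarily far along the quasi-geodesic $\Phi c_\infty$. Hence $\xi\in\Lambda$.

Otherwise there are $t$ and $t_i\to\infty$ such that $c_i[t,t_i]$ lies in a single run. We may assume that this run follows the chain $\gamma\Ch_i$ for a fixed $\gamma\neq\gamma_i$. It starts at a bounded index and crosses more and more copies. So a copy of $\gamma\Ch_i$ nearest to $\gamma_i\Ch_i$ has index $j_i\to\infty$. By Proposition \ref{necklace}(1), $\xi_i$ lies in the $\rho_i(\gamma)$-image of ball number $j_i$ of $\hh^i$. These balls accumulate only on $\sigma$, so $\xi\in\rho(\gamma)\sigma$. This proves \eqref{accum}.

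If the lemma fails, there are distinct $\gamma_i$ such that $\rho_i(\gamma_i)(Y\cup E_i)$ meets $Y$. By \eqref{accum}, $\rho_i(\gamma_i)E_i$ misses $Y$ for large $i$. Take a closed ball $E'$ in the interior of $E-\sigma$; it lies in $E_i$ for large $i$. By \eqref{accum}, its images under $\rho_i(\gamma_i^{\pm1})$ accumulate only in $\Lambda\cup\rho(\Gamma)\sigma$, which has no interior. So the sequence $\rho_i(\gamma_i)$ is unbounded, and its attracting and repelling points lie outside $Y$. By the convergence property, $\rho_i(\gamma_i)Y$ misses $Y$ as well, a contradiction.
\end{proof}

\section{Filling the Sphere}

We now add one more generator and remove the domain of discontinuity, one open set at a time. We treat free products first, and then modify the argument to obtain closed surface groups.

\subsection{Free Products}

Fix an initial track. By Lemma \ref{stable}, the open set $\Omega-\rho(\Gamma)E$ is nonempty, since it contains points just inside the wall. Choose a small wandering ball in it, and an orientation-preserving M\"obius transformation $s$ which maps $\overline\Tu$ into that ball. We keep $s$ fixed from now on, and extend the representation of every track to $\Gamma^*=\Gamma*\langle s\rangle$. Where only one track is involved, we omit $\rho$ from the notation.

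Call a track \emph{admissible} if $s\overline\Tu\subset\Omega$ and the $\Gamma$-translates of $E$ and $s\overline\Tu$ are pairwise disjoint. The initial track is admissible. The \emph{room} of an admissible track is the open set
$$\Ro=\Omega-\Gamma(E\cup s\overline\Tu).$$

\begin{lemma}\label{klein}
For an admissible track the following hold.
\begin{enumerate}
\item $\Gamma^*$ acts discretely and faithfully, and $g\Ro\cap\Ro=\emptyset$ for $g\notin\Gamma$.
\item Each component of $\Omega$ contains exactly one component of $\Ro$.
\item Every nonempty open subset of $\Omega(\Gamma^*)$ has a $\Gamma^*$-translate which meets $\Ro$.
\item Elements not conjugate into $\Gamma$ are loxodromic.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $s$ sends $\Sp-E$ onto $s\Tu$, and $s^{-1}$ sends $\Sp-s\Tu$ onto $E$. The usual ping-pong argument shows that the translates of the \emph{tile} $\Sp-\Gamma(E\cup s\Tu)$ by distinct cosets $g\Gamma$ are disjoint. This gives (1).

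The sets removed from $\Omega$ are disjoint, closed and locally finite in $\Omega$. Apart from its tip, the frontier of each is a translate of the wall, which is a connected hypersurface. A path in $\Omega$ between points of $\Ro$ can be made to miss the tips. It can then be rerouted along the walls and pushed off into $\Ro$. This gives (2).

For the rest, enlarge $\Tu$ to $\Tu^+$ by adding a small open ball about $\zeta$, and put $E^+=\Sp-\Tu^+$. The translates of $E^+$ and $s\overline{\Tu^+}$ are disjoint compact subsets of $\Omega$, so ping-pong applies to them as well. A cyclically reduced word involving $s$ now maps a nonempty proper compact set into its own interior, which gives (4).

A thin neighborhood of $\partial\Tu^+$ is wandering for $\Gamma^*$. So $\partial\Tu^+\subset\Omega(\Gamma^*)$, and the diameters of its translates tend to zero. A point lying in no translate of the new tile is enclosed by infinitely many of them, so it is a limit point. Hence a translate of the given open set meets the new tile, and therefore meets $\Ro$ or the open set $\Tu^+-\overline\Tu$. In the second case apply $s$, which maps that set into $\Ro$. This gives (3).
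\end{proof}

\begin{lemma}\label{onestep}
Let $\hh$ be admissible, let $V\subset\Sp$ be an open ball, and let $Z\subset\Ro$ be a compact set which is wandering for $\Gamma$. There is an admissible track $\hh'$, with $\rho'$ arbitrarily close to $\rho$, such that the limit set of $\rho'(\Gamma^*)$ meets $V$. Moreover, a compact subset $Z'\subset Z$, of measure arbitrarily close to that of $Z$, lies in the room of $\hh'$ and is wandering for $\rho'(\Gamma)$.
\end{lemma}

\begin{proof}
If the limit set already meets $V$, take $\hh'=\hh$. Otherwise, consider the image under $s$ of a short straight prolongation of the track beyond $\zeta$. Except for $s\zeta$, it lies in a component $\Ro_0$ of $\Ro$. By Lemmas \ref{klein}(2), \ref{klein}(3) and \ref{components}, there is $g\in\Gamma^*$ such that $gV$ meets $\Ro_0$.

Extend this image within $\Ro_0$ to an arc ending in $gV$. Since $\dim\Sp\geq3$, general position allows us to take the arc smooth, disjoint from $s(\infty)$, and embedded in $\Omega/\Gamma$. It misses $s\overline\Tu$ except at its start. So we may arrange that it is $s\sigma$ for a continuation $\sigma\subset E$. Let the tracks $\hh^i$ follow $\sigma$.

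The set $\Gamma s\sigma$ has measure zero. Choose a compact $Z'\subset Z-\Gamma s\sigma$ of nearly full measure. The compact set $s(\overline\Tu\cup\sigma)\cup Z'$ is wandering for $\Gamma$ and lies in $\Omega-\Gamma E$. So it has a compact neighborhood $Y$ with the same two properties. We claim that for large $i$, the set $Y$ is wandering for $\rho_i(\Gamma)$ and misses $\rho_i(\Gamma)E_i$. Lemma \ref{stable} handles all but finitely many group elements. For the rest, use $\rho_i\to\rho$ and the fact that $E_i$ lies in arbitrarily small neighborhoods of $E$.

For large $i$, the set $s\overline{\Tu_i}$ lies in the interior of $Y$ and misses $Z'$. Together with Proposition \ref{necklace}(1), this shows that $\hh^i$ is admissible and that $Z'$ lies in its room. The new tip is a limit point of $\rho_i(\Gamma)$. Its image under $s$ is the endpoint of $s\sigma$, which lies in $\rho_i(g)V$ for large $i$. So the limit set of $\rho_i(\Gamma^*)$ meets $V$.
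\end{proof}

\begin{theorem}\label{freeprod}
The group $\Gamma^*$ has a discrete faithful representation in $\Isom(\Hn)$ whose limit set is $\Sp$ and whose quotient contains embedded balls of arbitrarily large radius. If $M_0$ is closed, it can be chosen to have no parabolic elements.
\end{theorem}

\begin{proof}
Let $V_1,V_2,\dots$ be open balls forming a base for $\Sp$. Start with the initial track and a closed wandering ball $Z_0$ in its room. Apply Lemma \ref{onestep} repeatedly. We obtain admissible tracks with representations $\rho_j$, and compact sets $Z_0\supset Z_1\supset\cdots$, each with more than half the measure of $Z_0$, such that the limit set of $\rho_j$ meets $V_j$.

There is then $\gamma_j\in\Gamma^*$ such that $\rho_j(\gamma_j)o$ lies in the open half-space bounded by $V_j$. This is an open condition on the representation. Choose $\rho_{j+1}$ within $2^{-j}$ of $\rho_j$ on the generators, and so close that the first $j$ of these conditions persist. The $\rho_j$ converge to a representation $\rho_\infty$, which is discrete and faithful by Theorem \ref{closed}. Its orbit of $o$ meets the closed half-space over every $V_j$, so its limit set is $\Sp$.

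The set $Z=\bigcap Z_j$ has positive measure, and by Lemma \ref{klein}(1) it is wandering for every $\rho_j(\Gamma^*)$. The measure of $gZ\cap Z$ is a continuous function of the isometry $g$. So Lemma \ref{balls} applies to $\rho_\infty$.

If $M_0$ is closed, each $\rho_j$ is purely loxodromic, by Proposition \ref{necklace}(3) and Lemma \ref{klein}(4). Enumerate $\Gamma^*-\{1\}$. Add the open conditions that the translation length of the $j$th element remain greater than half its value under $\rho_j$. Then $\rho_\infty$ is purely loxodromic.
\end{proof}

\subsection{Closed Surfaces}

\begin{theorem}\label{surface}
Some closed orientable surface group has a discrete faithful representation in $\Isom^+(\Hn)$ whose limit set is $\Sp$ and whose quotient contains embedded balls of arbitrarily large radius.
\end{theorem}

\begin{proof}
We first give an outline. We regard the free group $\Gamma^*$ as the fundamental group of a surface with boundary, and realize the boundary curves by loops in $\Omega(\Gamma^*)/\Gamma^*$. Reflections in chains of balls along these loops extend $\Gamma^*$ to the group of a closed 2-orbifold. We then repeat the filling argument, keeping away from the balls.

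\smallskip
\emph{Step 1. The loops.}
Take $M_0$ cusped. Then $A$ is the fundamental group of a compact surface with boundary elements $c_1,\dots,c_q$. These are parabolic in $G$, so $\chi(c_j)=1$. For the initial track, let $U$ be the component of $\Omega$ which contains the wall. By Lemma \ref{components}, after conjugating the decomposition $\Gamma=A*\langle t'_1,\dots,t'_m\rangle$, we may assume that the $c_j$ and the $t'_i$ preserve $U$. Choose $s$ so that $s\overline\Tu\subset U$.

Adding $m+1$ holes to the fiber gives a compact surface $\Sigma$ with fundamental group $\Gamma^*$ and, up to inversion, boundary elements
$$c_2,\dots,c_q,\quad t'_1,\dots,t'_m,\quad s,\quad c_1t'_1\cdots t'_ms .$$
The set $\Ro\cap U$ is connected by Lemma \ref{klein}(2). So for each boundary element $w$ there is a path from some point $p$ to $wp$ whose interior lies in $\Ro\cap U$. For the last two elements we take $p\in\partial B_0-B_1$, and make the path orthogonal to the translates of the wall at its ends. For the others we take $p\in\Ro$. We may assume that these paths project to disjoint smooth simple loops in $\Omega(\Gamma^*)/\Gamma^*$.

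\smallskip
\emph{Step 2. The orbifold group.}
Give $\Omega(\Gamma^*)$ an invariant conformal metric. Place small round balls, of radius about $r$, at equal intervals of about $3r$ along each loop, starting at $p$. Between consecutive balls insert the ball which is orthogonal to both and centered on their line of centers. Do this along the chosen paths, and extend equivariantly. For small $r$, the picture is locally close to unit balls spaced 3 apart on a line, joined by balls of radius $\sqrt5/2$. Hence:
\begin{itemize}
\item[(a)] two $\Gamma^*$-translates of the chosen balls meet only if they are consecutive, and then they are orthogonal;
\item[(b)] each chosen ball lies in $\Ro$, except for two balls $D$ which cross $\partial B_0$ and miss all other $B_k$. For these, $D$ and $sD$ lie in $\Omega$, and among the translates of $E$ and $s\overline\Tu$ the ball $D$ meets only $E$, while $sD$ meets only $s\overline\Tu$.
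\end{itemize}

By (a) and Poincar\'e's theorem, the reflections in all these balls generate a discrete right-angled Coxeter group $Q$. Its fundamental polyhedron is the complement of the corresponding half-spaces, and is $\Gamma^*$-invariant. So $\hat\Gamma=Q\rtimes\Gamma^*$ acts discretely and faithfully. A set which is wandering for $\Gamma^*$ and misses the balls is wandering for $\hat\Gamma$.

The group $\hat\Gamma$ is generated by $\Gamma^*$ and, for each boundary element $w$, involutions $r_1,\dots,r_N$. The relations say that $r_j$ commutes with $r_{j+1}$, and that $r_N$ commutes with $wr_1w^{-1}$. This is the orbifold group of $\Sigma$ with each boundary curve made into a mirrored right-angled polygon. So it has an orientation-preserving subgroup $\Pi$ of finite index which is a closed orientable surface group.

For a nearby representation $\rho'$ of $\Gamma^*$, keep all the chosen balls except the last inserted ball on each path. Define that one to be orthogonal to its predecessor and to the $\rho'(w)$-image of the first ball. This extends $\rho'$ continuously to $\hat\Gamma$.

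\smallskip
\emph{Step 3. Filling.}
We prove Lemma \ref{onestep} for $\hat\Gamma$ and for admissible tracks satisfying (a) and (b), with $Z$ disjoint from the balls.

Suppose $V\subset\Omega(\hat\Gamma)$. The mirrors of $Q$ are locally finite there. So some $Q$-translate of $V$ contains an open set outside the balls, and by Lemma \ref{klein}(3) a further translate meets $\Ro$ outside the balls. By (b), the balls meet $\Ro$ in a locally finite family of disjoint chains, each with connected frontier in $\Ro$. As in Lemma \ref{klein}(2), removing them disconnects no component of $\Ro$. We may therefore choose the arc $s\sigma$ to miss all $\Gamma^*$-translates of the balls.

Let $Y'$ be a small compact neighborhood of the chosen balls and the two balls $sD$. It lies in $\Omega$ and misses $\Gamma\sigma$. Apply Lemma \ref{stable} to $Y\cup Y'$. For large $i$, the set $Y\cup Y'$ can meet a $\rho_i(\Gamma)$-translate of itself or of $E_i$ only for a fixed finite set of group elements. Hence (b) persists by continuity, and $Z'$ stays disjoint from the balls.

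By (b), each chosen ball lies in the union of the tile and its image under $s^{-1}$. So if $\rho_i(g)$ carries one chosen ball to meet another, then $g=s^{-\varepsilon'}\gamma s^{\varepsilon}$, with $\varepsilon,\varepsilon'\in\{0,1\}$ and $\gamma$ in that finite set. Hence (a) also persists by continuity. The rest of the proof of Lemma \ref{onestep} is unchanged.

Now run the induction of Theorem \ref{freeprod} with $\hat\Gamma$ in place of $\Gamma^*$, starting with a ball $Z_0$ disjoint from the reflection balls. By Theorem \ref{closed}, the limit is discrete and faithful on $\Pi$. Its orbits accumulate on all of $\Sp$, since $\Pi$ has finite index in $\hat\Gamma$, and Lemma \ref{balls} applies as before.
\end{proof}

The statement about surface groups in Theorem \ref{main} is Theorem \ref{surface}. For the remaining statements, take the orientation-preserving subgroup of the group in Theorem \ref{freeprod}. It has index two, and by the Kurosh theorem it is the free product of $A\cap\ker\chi$ and a free group of finite rank. When $M_0$ is cusped it is free, which completes the proof of Theorem \ref{main}. When $M_0$ is closed we obtain Theorem \ref{nocusps}.

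\end{document}
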